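\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\HH}{{\cal H}}
\newcommand{\OO}{{\cal O}}
\newcommand{\wV}{\widetilde V}
\newcommand{\wZ}{\widetilde Z}
\newcommand{\wU}{\widetilde U}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\begin{center}
\large\bf Mori structures on Fano double spaces\\ of arbitrary index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We describe, up to square birational equivalence, all Mori fibre spaces birational to a Fano double space $V\to\PP^n$ of arbitrary index $r$, when $n$ is large compared with $r$. The branch divisor may be any non-singular hypersurface, or may have canonical singularities along a set of small dimension. No conditions of general position are imposed. Every such Mori fibre space is a double cover of a Mori structure on $\PP^n$. The structures on $\PP^n$ that occur are characterized by a condition on the system of hyperplanes alone, so the answer depends only on $n$ and $r$. For index three we list them. In particular, a double space of index three has exactly five types of $\QQ$-factorial terminal Fano models of Picard number one.

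Bibliography: 27 items.
\end{quote}

14E05, 14E07, 14E30, 14J45\vspace{0.3cm}

{\bf 1. Statement of the main result.} Let $\PP=\PP^n$ be the complex projective space and $W=\{F=0\}\subset\PP$ a hypersurface of degree $2m\leqslant 2n$. Let $\sigma\colon V\to\PP$ be the double cover branched over $W$, with Galois involution $\iota$. Put
$$
r=n+1-m,\qquad s=\dim\Sing W,
$$
where $s=-1$ if $W$ is non-singular. We assume that $W$ has canonical singularities and that $s\leqslant n-4$. Then $V$ is a factorial terminal Fano variety of index $r$:
$$
\operatorname{Cl}V={\mathbb Z}H,\qquad K_V=-rH.
$$
Here and below $H$ denotes the pull back of the class of a hyperplane.

A {\it Mori structure} on $V$ consists of a field $\CC\subset\KK\subset\CC(V)$, algebraically closed in $\CC(V)$, and a $\QQ$-factorial terminal Fano variety $X$ over $\KK$ of positive dimension and Picard number 1 whose function field is $\CC(V)$. These are the generic fibres of the Mori fibre spaces birational to $V$, with $\KK$ the function field of the base. Two birational maps onto Mori fibre spaces define the same structure when they differ by a square map, that is, by a fibrewise birational map which is biregular on the generic fibre.

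Let $P/\KK$ be a Mori structure on $\PP$, and let $\HH$ be the strict transform on $P$ of the system of hyperplanes. We say that this structure has {\it weight} $m$ if
$$
\mbox{the pair }(P,m\HH)\mbox{ is terminal and }-(K_P+m\HH)\mbox{ is ample.}
$$
Discrepancies of the pair are computed on a resolution where $\HH$ is free. This condition does not involve $W$.

{\bf Theorem 1.} {\it For every $r\geqslant 1$ there is a number $N(r)$ such that the following holds whenever $n\geqslant N(r)(s+2)$.

{\rm (i)} For every Mori structure $X/\KK$ on $V$, the involution $\iota$ acts trivially on $\KK$ and biregularly on $X$. The quotient $P=X/\iota$ is a Mori structure of weight $m$ on $\PP$, and $K_X$ is the pull back of $K_P+m\HH$.

{\rm (ii)} For every Mori structure $P/\KK$ of weight $m$ on $\PP$, the normalization of $P$ in $\CC(V)$ is a Mori structure on $V$.

Thus the Mori structures on $V$ are in bijection with the Mori structures of weight $m$ on $\PP$.}

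In particular, the theorem applies to every non-singular double space of index $r$ and dimension at least $N(r)$.

{\bf Corollary 1.} {\it Under the assumptions of Theorem 1 the following holds.

{\rm (i)} Every rationally connected fibration $V\dashrightarrow S$ with fibres of positive dimension factors through $\sigma$, and $\dim S\leqslant r-1$. If equality holds, the general fibre is the preimage of a linear subspace. In particular, $V$ is not rational.

{\rm (ii)} Every birational map of $V$ onto a non-singular Fano variety of Picard number 1 is an isomorphism.}

For index three we can write down all the structures. A net of curves on a surface is {\it homaloidal} if it has no fixed components and defines a birational map onto $\PP^2$.

{\bf Theorem 2.} {\it Let $r=3$ and $n\geqslant N(3)(s+2)$. The Mori structures on $V$ are of the following kinds.

{\rm (i)} The base is a surface. The fibres are the preimages of linear subspaces of codimension 2. Every two-dimensional family of such subspaces with one member through a general point occurs.

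{\rm (ii)} The base is $\PP^1$. The fibres are double covers of hyperplanes, of quadrics of rank $\geqslant4$, or of cones over the Veronese surface, projected birationally onto quartic hypersurfaces in $\PP$. All three cases occur.

{\rm (iii)} The base is a point. Then $X$ is a double cover of one of the following $n$-dimensional varieties $P$, with hyperplane class $A$.}
\begin{center}\small
\begin{tabular}{l|c|l|c}
$P$ & $A^n$ & base points of the net & $-K_X$\\ \hline
$\PP^n$ & 1 & none & $3A$\\
a quadric of rank $\geqslant5$ & 2 & one simple & $2A$\\
the cone over $v_2(\PP^2)$ & 4 & three simple & $\frac32A$\\
the cone over a non-singular linear & 5 & one double & $A$\\
\quad section of ${\rm Gr}(2,5)$ of dimension $\geqslant3$ &&&\\
the cone over $v_2(\PP^3)$ & 8 & one double, three simple & $A$
\end{tabular}
\end{center}
{\it The map $P\dashrightarrow\PP$ is determined by a non-singular surface section $\Sigma\subset P$ and a homaloidal net of hyperplane sections of $\Sigma$ with the indicated, possibly infinitely near, base points. It is given by the hyperplanes which contain $\Sigma$ or cut out a curve of the net. Every such choice of $P$, $\Sigma$ and the net gives a Fano model of $V$, and all five types occur.}

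These results have two limitations. The number $N(r)$ depends on the boundedness of Fano varieties, and we do not compute it. Also, we describe generic fibres only, and do not classify the square maps.

Section 2 states the key technical result, Theorem 3. Sections 3 and 4 deduce the claims above from it, and Sections 5--9 prove it. Throughout, ``$n$ is large'' means that $n/(s+2)$ exceeds a bound depending only on the constants fixed earlier.\vspace{0.3cm}

{\bf 2. The defect of a mobile class.} A {\it model} is a birational morphism $\mu\colon Y\to\PP$, where $Y$ is non-singular and projective and the exceptional divisor has simple normal crossings (snc). For a $\mu$-exceptional prime divisor $E$, let $a_E$ be its discrepancy and put $\omega_E=\operatorname{ord}_EW$. By inversion of adjunction the pair $(\PP,W)$ is purely log terminal, so
\begin{equation}\label{omega}
\omega_E\leqslant a_E.
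\end{equation}
We call $Y$ a {\it double model} if its normalization $\wV$ in $\CC(V)$ is non-singular. Double models can be chosen arbitrarily high: make the branch divisor snc and then blow up the pairwise intersections of its components. Writing $\sigma$ also for $\wV\to Y$, we have
\begin{equation}\label{can}
K_{\wV}=\sigma^*\Big(K_Y+mH-\sum\lfloor\omega_E/2\rfloor E\Big),\qquad
K_{\wV/V}=\sigma^*\sum\big(a_E-\lfloor\omega_E/2\rfloor\big)E.
\end{equation}
By (\ref{omega}), this confirms that $V$ is terminal.

An exceptional divisor $E$ is {\it special} if $\omega_E>0$ or $\sigma^{-1}(E)$ is reducible. When $\omega_E=0$, reducibility means that $F/x^{2m}$ is a square in $\CC(E)$, where $x$ is a general linear form. A {\it moving curve} is a very general member of a covering family of irreducible curves. It has non-negative intersection with every pseudoeffective class.

A {\it mobile class} on $V$ is a semiample $\QQ$-divisor class $M$ on some $\wV$, identified with its pull backs. We can write $M=dH-E_M$, where $E_M$ is effective and exceptional over $V$. Its {\it defect} is
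$$
\delta(M)=\sup\{\delta\ |\ K_{\wV/V}+M-\delta H\mbox{ is pseudoeffective}\}.
$$
This number does not depend on the model. Mobile classes on $\PP$ and their defects are defined in the same way, with $K_{Y/\PP}$ in place of $K_{\wV/V}$. The relative canonical divisors are effective, so in both cases
\begin{equation}\label{scale}
0\leqslant\delta(M)\leqslant d,\qquad
\delta(M)\leqslant\delta(\lambda M)\leqslant\lambda\delta(M)\quad\mbox{for }\lambda\geqslant1.
\end{equation}
The {\it mean} of a mobile class $M$ on $V$ is the mobile class $L$ on $\PP$ with $\sigma^*L=\frac12(M+\iota^*M)$.

{\bf Theorem 3.} {\it Fix $r$ and let $n$ be large. Let $M$ be a mobile class on $V$ whose mean $L$ has defect $\delta\leqslant2r$. Then $\delta(M)=\delta$. Moreover, on every sufficiently high double model:

{\rm (i)} there is a moving curve $\ell\subset Y$ which meets no special divisor and satisfies $(K_{Y/\PP}+L-\delta H)\cdot\ell=0$;

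{\rm (ii)} the class $K_{\wV/V}+M-\delta H$ is $\QQ$-linearly equivalent to an effective divisor whose support contains the preimage of every special divisor.}

No bound on the degree $d$ is assumed here.\vspace{0.3cm}

{\bf 3. Descent and lifting of Mori structures.} We deduce Theorem 1 from Theorem 3.

{\bf Proof of Theorem 1, (i).} Extend $X$ to a morphism $\pi\colon{\cal X}\to S$ of normal projective varieties, with an ample class $M$ on ${\cal X}$ restricting to $-K_X$. Let $\wV$ dominate ${\cal X}$, and let $R_j$ be the horizontal prime divisors on $\wV$ that are exceptional over ${\cal X}$. Since $X$ is terminal, after adding to $M$ the pull back of an ample divisor on $S$ we have
\begin{equation}\label{nf}
K_{\wV}+M\sim_{\QQ}\sum b_jR_j+G+\pi^*A_S,\qquad b_j>0,
\end{equation}
with $G$ effective and vertical and $A_S$ ample. A relation of this form persists on higher models. The class (\ref{nf}) is effective and not big, so $\delta(M)=r$.

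Let $L$ be the mean of $M$. For $j\gg0$ we have $\delta(2^{-j}L)\leqslant2r$. Whenever this inequality holds and $j\geqslant0$, Theorem 3 and (\ref{scale}) give
$$
\delta(2^{-j}L)=\delta(2^{-j}M)\leqslant r,\qquad\mbox{hence}\quad\delta(2^{1-j}L)\leqslant2r.
$$
By descending induction, $\delta(L)=r$.

Take the curve $\ell$ of Theorem 3 and put $\gamma=\sigma^*\ell$. This cycle is $\iota$-invariant, and (\ref{can}) gives $(K_{\wV}+M)\cdot\gamma=0$. By (\ref{nf}), $\gamma$ is contracted by $\pi$ and is disjoint from all $R_j$. The branch divisor of $\wV\to Y$ has degree $2mH\cdot\ell>0$ on $\ell$, so $\gamma$ is connected. Therefore $\pi\circ\iota=\pi$.

Every prime divisor on $X$ is ample. Hence a prime divisor on $\wV$ has positive degree on $\gamma$ if and only if it defines a divisor on $X$. The first of these properties is $\iota$-invariant. So $\iota$ acts on the Fano variety $X$ as an isomorphism in codimension 1, and thus biregularly.

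The quotient $P=X/\iota$ is $\QQ$-factorial of Picard number 1. The generic fibre $Y_{\KK}$ is a resolution of it, say $q\colon Y_{\KK}\to P$. The divisors of $P$ meet $\ell$, so none of them is special. By (\ref{can}), $K_X$ is the pull back of $K_P+m\HH$. Write
$$
K_{Y_{\KK}}+mH=q^*(K_P+m\HH)+\sum c_jR'_j,
$$
where the sum is over all $q$-exceptional divisors. On the generic fibre, (\ref{can}) gives
\begin{equation}\label{disc}
\sum b_jR_j=\sigma^*\Big(\sum c_jR_j'-\sum\lfloor\omega_E/2\rfloor E\Big).
\end{equation}
Hence all $c_j>0$, and $P$ has weight $m$. Q.E.D.

{\bf Proof of Theorem 1, (ii).} Extend $P$ over a projective base $S$. As above, we find a mobile class $L$ restricting to $-(K_P+m\HH)$ such that
$$
K_Y+mH+L\sim_{\QQ}\sum c_jR'_j+G+\pi^*A_S,\qquad c_j>0.
$$
Then $\delta(L)=r$, and Theorem 3 applies to $M=\sigma^*L$. The curve $\ell$ is vertical and disjoint from all $R'_j$, so it meets every divisor of $P$. Thus no divisor of $P$ is special. Since $\ell$ meets the branch divisor, the fibres of $\wV\to S$ are connected.

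Let $X$ be the normalization of $P$ in $\CC(V)$. The group $\operatorname{Cl}X$ is generated by the pull back of $\HH$ and by the divisors of $X$ that are exceptional over $V$. All these are pull backs from $P$, so $X$ is $\QQ$-factorial of Picard number 1. By (\ref{can}), $K_X$ is the pull back of $K_P+m\HH$. So $X$ is Fano, and its discrepancies $b_j$ are given by (\ref{disc}).

On the generic fibre, the effective divisor of Theorem 3, (ii) is $\QQ$-linearly equivalent to the exceptional divisor $\sum b_jR_j$, and is therefore equal to it. Hence $b_j>0$ when $R_j$ lies over a special divisor. For the other $R_j$, positivity follows from (\ref{disc}). Thus $X$ is terminal. Q.E.D.\vspace{0.3cm}

{\bf 4. Explicit descriptions.} The following standard lemma is used here and in Section 8.

{\bf Lemma 1.} {\it Let $(Q,\Delta)$ be a projective klt pair with $-(K_Q+\Delta)$ ample. Let $A$ be an ample $\QQ$-Cartier Weil divisor and $Q_1\in|A|$ a normal prime divisor. Assume that $A$ is Cartier outside a subset of codimension $\geqslant2$ in $Q_1$. Then $H^0(Q,jA)\to H^0(Q_1,jA|_{Q_1})$ is surjective for $j\geqslant1$. If $jA|_{Q_1}$ is Cartier, or free, then so is $jA$.}

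{\bf Proof.} The sheaves $\OO_Q(jA)$ and $\OO_Q(jA-Q_1)$ are Cohen--Macaulay \cite[5.25]{KM}. So is their quotient, which is therefore $\OO_{Q_1}(jA|_{Q_1})$. Surjectivity follows from Kawamata--Viehweg vanishing. If the quotient is invertible at a point, lift a local generator. The zero divisor of the lift is $\QQ$-Cartier and meets $Q_1$ in codimension $\geqslant2$, so it is empty near that point. Q.E.D.

Let $P/\KK$ have weight $m$, and let $Q$ be the general fibre. Put $d=\dim Q$ and $-K_Q\equiv\theta\HH$, so that $\theta>m$. The system $\HH$ maps $Q$ birationally onto its image.

If $(Q,k\HH)$ is terminal and $k\geqslant1$, then the base locus of $\HH$ has codimension $\geqslant3$. A general $Q_1\in\HH$ is normal, and $(Q_1,(k-1)\HH|_{Q_1})$ is terminal by adjunction. Iterating, we obtain terminal varieties $Q\supset Q_1\supset\dots\supset Q_i$ for $i\leqslant\min(m,d-1)$. It also follows that
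\begin{equation}\label{bs}
\mbox{the base locus of $\HH$ on $Q$ is empty or has dimension }\leqslant d-m-2.
\end{equation}

{\bf Proof of Corollary 1.} (i) By the relative minimal model program it suffices to consider Mori structures. Pulling back a $d$-form by a general projection to $\PP^d$ shows that $K_Q+(d+1)\HH$ is effective. Hence $m<\theta\leqslant d+1$, and the base has dimension $n-d\leqslant r-1$. If $d=m$, then $\HH$ is free by (\ref{bs}). On the curve section we get $(\theta-d+1)\HH^d\leqslant2$. So $\HH^d=1$ and $Q$ is a linear subspace.

(ii) Let $X$ be a non-singular Fano model of Picard number 1. No divisor of $P$ is special, so the pull back of $F$ vanishes on $X$ exactly along $2R$, where $R$ is the strict transform of the ramification divisor. The divisor $R$ is fixed pointwise by $\iota$ and so is non-singular. Over a base point of $\HH$ it would have multiplicity $\geqslant m$. Hence $\HH$ is free. Then $P\to\PP$ is finite and birational, so it is an isomorphism. Q.E.D.

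{\bf Proof of Theorem 2.} Now $m=n-2$ and $n-2\leqslant d\leqslant n$. The case $d=n-2$ follows from Corollary 1 and Theorem 1, (ii). Let $d\geqslant n-1$.

The surface $\Sigma=Q_{d-2}$ is terminal, hence non-singular. By (\ref{bs}) and Lemma 1, the class $A$ of $\HH$ is Cartier, and
$$
h^0(Q,A)=h^0(\Sigma,A)+d-2.
$$
By adjunction $\Sigma$ is a del Pezzo surface, with $A|_{\Sigma}\equiv-aK_{\Sigma}$ and $1/a=\theta-d+2>n-d$.

Suppose that $a<1$. The canonical class of a del Pezzo surface other than $\PP^2$ and $\PP^1\times\PP^1$ is primitive. So $(\Sigma,A)$ is a plane, a quadric or the Veronese surface. Then $h^0(Q,A)=A^d+d$, that is, the $\Delta$-genus is zero. By \cite[\S5]{Fujita}, $Q$ is a variety of minimal degree. Hence it is a linear space, a quadric or a Veronese cone. If $d=n-1$, then $a<1$ and $\HH$ is free, which gives the list in (ii). If $d=n$, we obtain the first three lines of the table.

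Let $d=n$ and put $k=K_{\Sigma}^2$. The restriction of $\HH$ to $\Sigma$ is a homaloidal net. Its base multiplicities $\nu_1\geqslant\nu_2\geqslant\dots$ satisfy
\begin{equation}\label{hom}
\sum\nu_i=ak-3,\qquad\sum\nu_i^2=a^2k-1.
\end{equation}

Suppose that $a>1$. On the terminal threefold $Q_{n-3}$ we have $-K\equiv(1+1/a)A$ and $\chi(-A)=0$. The Riemann--Roch formula \cite[\S10]{Reid} gives
$$
A\cdot c_2=12+(a-1)k,\qquad-K\cdot c_2\leqslant24.
$$
Hence $(a+1)k\leqslant12$. In particular $k\leqslant5$, so $a$ is an integer. The inequality $(\sum\nu_i)^2\geqslant\sum\nu_i^2$ leaves three cases.

If $(k,a)=(4,2)$, then (\ref{hom}) has no solution.

If $(k,a)=(3,3)$, then $\nu_1=5$. A curve in $|-K_{\Sigma}|$ singular at the first base point gives $9\geqslant10$.

If $(k,a)=(2,5)$, then $\nu_1=7$. Since $h^0(-2K_{\Sigma})=7$, some curve in $|-2K_{\Sigma}|$ has a triple point there, and this gives $20\geqslant21$.

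It remains to consider $a=1$. Here (\ref{hom}) gives one double and $k-5$ simple base points, so $k\geqslant5$. The torsion class $K_P+(n-1)A$ is trivial, since the associated cyclic cover is connected and \'etale over the simply connected surface $\Sigma$. So $P$ is a terminal del Pezzo variety of degree $\geqslant5$ whose class group has rank 1. By \cite[Theorems 1.2 and 1.11]{KP}, such a variety is a cone over $v_2(\PP^3)$ or over a non-singular linear section of ${\rm Gr}(2,5)$ of dimension $\geqslant3$.

Conversely, the five varieties in the table are terminal and $\QQ$-factorial of Picard number 1, and $-(K_P+mA)$ is ample. General points with the indicated multiplicities define homaloidal nets. Take any $\Sigma$ and any homaloidal net, and define $\HH$ as in the statement. At a base point, in suitable formal coordinates, the base ideal of $\HH$ is
$$
(z_1,\dots,z_{n-2})+{\mathfrak b}(u_1,u_2),
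$$
where ${\mathfrak b}$ is the base ideal of the net. It has the same multiplicity as ${\mathfrak b}$, so $\HH$ defines a birational map. A divisorial valuation $v$ centred at this point has log discrepancy at least
$$
\sum v(z_i)+v(u_1)+v(u_2)\geqslant m\,v(\HH)+2.
$$
So $P$ has weight $m$, and Theorem 1, (ii) applies. Finally, general pencils of hyperplane sections of the first three varieties give the three cases of (ii). Q.E.D.\vspace{0.3cm}

{\bf 5. Scaling by a hyperplane.} We begin the proof of Theorem 3. Fix an integer $D\geqslant0$ and put $\tau=n-D$. A {\it $D$-pair} is a model $Y$ with an snc boundary $\Lambda$ such that $\Lambda$ is $\QQ$-linearly equivalent to a klt boundary and
$$
K_Y+\Lambda+\tau H\quad\mbox{is not pseudoeffective.}
$$
Let $Y_1$ be a minimal model of $(Y,\Lambda)$ over $\PP$ \cite{BCHM}. It is $\QQ$-factorial, and $(Y_1,\Lambda)$ is dlt. Denote by $\varphi(v)$ the log discrepancy of a divisorial valuation $v$ with respect to $(Y_1,\Lambda)$. If $G\geqslant0$ is $\QQ$-linearly equivalent to $K_Y+\Lambda$ over $\PP$, then every prime divisor $E\subset Y$ satisfies
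\begin{equation}\label{phi}
\varphi(E)\leqslant1-\mult_E\Lambda+\mult_EG.
\end{equation}
Indeed, the difference of the two sides is the order along $E$ of the image of $G$ on $Y_1$.

By the bound on the length of extremal rays, $K_{Y_1}+\Lambda+2nH$ is nef. Run the $(K_{Y_1}+\Lambda+\tau H)$-minimal model program with scaling of $H$. Since $H$ is big, it terminates \cite[Corollary 1.4.2]{BCHM}. We obtain
$$
Y_1\dashrightarrow\dots\dashrightarrow Y_l,\qquad g_i\colon Y_i\to T_i,\qquad t_1\geqslant\dots\geqslant t_l>\tau.
$$
Here the $g_i$ are the extremal contractions, and $g_l$ is a Mori fibre space. The transform $\HH$ of the system of hyperplanes is $g_i$-ample, and $K_{Y_i}+\Lambda+t_i\HH$ is nef and $g_i$-trivial. Let $B_i$ be the base locus of $\HH$ on $Y_i$, and $h\colon Y_i\setminus B_i\to\PP$ the induced morphism. Let ${\rm Ex}_i$ be the union of the positive-dimensional fibres of $g_i$.

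An effective $\QQ$-divisor $\Psi$ on $\PP$ is pulled back to $Y_1$ and then transformed to $Y_i$, without change of notation. Suppose that $(Y_1,\Lambda+\Psi)$ is lc and $\deg\Psi\leqslant t_i$. Then $(Y_i,\Lambda+\Psi)$ is lc, because the preceding steps are non-positive for this pair. If $\deg\Psi\leqslant\tau$, the steps are negative, and the dlt property is preserved as well.

We use the following connectedness theorem \cite[\S6]{Ambro}. If the log canonical class of an lc pair is anti-ample with respect to a contraction, then the lc centres meeting a given fibre all contain one lc centre which meets that fibre.

{\bf Proposition 1.} {\it {\rm (i)} We have $\dim B_i\leqslant D$ and $\dim g_i({\rm Ex}_i)\leqslant D$.

Assume that $(Y_1,\Lambda+\Psi)$ is lc, where $\deg\Psi=e$.

{\rm (ii)} The centre $Z\subset\PP$ of any lc place $v$ of this pair has dimension $\geqslant\tau-e-2$.

{\rm (iii)} For every point $p\in\PP$ and every divisorial valuation $v$,}
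$$
\varphi(v)\geqslant v(\Psi)+(\tau-e-2)\,v({\mathfrak m}_p).
$$

{\bf Proof.} Let $H_1,H_2,\dots$ be general hyperplanes.

(i) The pair $(Y_i,\Lambda+H_1+\dots+H_{\tau})$ is dlt, so $H_1\cap\dots\cap H_{\tau}\subset Y_i$ has dimension at most $D$ \cite[4.16]{Kol13}. This set contains $B_i$. Each $H_j$ meets every positive-dimensional fibre of $g_i$. By the connectedness theorem, so does their intersection.

(ii) Let $i$ be the first index for which the centre $C$ of $v$ on $Y_i$ lies in ${\rm Ex}_i$. The preceding steps are isomorphisms at the generic point of the centre. So $C\not\subset B_i$, and $C$ is an lc centre of $(Y_i,\Lambda+\Psi)$.

Put $k=\lfloor\tau-e\rfloor-1$, which we may assume positive. The pair $(Y_i,\Lambda+\Psi+H_1+\dots+H_k)$ remains lc after adding $H_{k+1}$, so none of its lc centres lies in $B_i$. By the connectedness theorem, $C\cap H_1\cap\dots\cap H_k$ contains an lc centre. Hence $Z$ meets a general linear subspace of codimension $k$.

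(iii) Let $\Psi_p$ be the average of a very large number of general hyperplanes through $p$. For $b\leqslant n$ the pair $(Y_1,\Lambda+\Psi+b\Psi_p)$ is lc outside the fibre over $p$. If its lc threshold $b$ is less than $n$, there is an lc place with centre $p$, and (ii) gives $b\geqslant\tau-e-2$. It remains to use $v(\Psi_p)\geqslant v({\mathfrak m}_p)$. Q.E.D.

Keep the notation of the proof of (ii). Let $\Phi$ be a component of a general fibre of $C\to g_i(C)$. Let $Z'$ be the closure of $h(\Phi\setminus B_i)$, and $\wZ\to Z'$ any resolution. Proposition 1 gives
\begin{equation}\label{dimZ}
\dim\Phi\geqslant\dim Z'\geqslant n-2D-e-2.
\end{equation}
Since $\HH$ is ample on $\Phi$, the fibres of $h$ on $\Phi\setminus B_i$ have dimension at most $\dim B_i+1\leqslant D+1$.

Assume that the right hand side of (\ref{dimZ}) is at least $D+2$. Let $\Gamma\subset\Phi$ be the curve cut out by general members of a very ample multiple of $\HH|_{\Phi}$. It misses $B_i$, and its normalization maps to $\wZ$.

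{\bf Proposition 2.} {\it We have $K_{\wZ}\cdot\Gamma\leqslant(e-\tau)\,H\cdot\Gamma$.}

{\bf Proof.} Let $H'$ be a general effective $\QQ$-divisor on $\PP$ of degree $t_i-e$ with small coefficients. The pair $(Y_i,\Lambda+\Psi+H')$ is lc, and its log canonical class is trivial over $T_i$. Take a dlt modification of this pair and the centre of $v$ on it. Let $U$ be a component, mapping onto $\Phi$, of a general fibre of this centre over $g_i(C)$. Adjunction gives a dlt pair $(U,\Delta_U)$ with $K_U+\Delta_U\sim_{\QQ}0$. Outside the preimage of $B_i$ we have $\Delta_U\geqslant h^*H'$.

Choose a log resolution $\wU\to U$ with a morphism $f\colon\wU\to\wZ$, and let $K_{\wU}+\Theta$ be the pull back of $K_U+\Delta_U$. Blowing up $\wZ$ can only increase $K_{\wZ}\cdot\Gamma$. So by flattening \cite[Lemma 7.3]{Viehweg} we may assume that every $f$-exceptional divisor is exceptional over $U$.

Let $\Theta^h$ be the part of $\Theta$ formed by the components which have positive coefficient and dominate $\wZ$. Then $(\wU,\Theta^h)$ is lc, and $K_{\wU}+\Theta^h$ is $\QQ$-effective on the generic fibre of $f$. Direct images of relative log pluricanonical sheaves of lc pairs are weakly positive \cite[Theorem 1.1]{Fujino}. Therefore, for every ample $\QQ$-divisor $A$ on $\wZ$, the class
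$$
K_{\wU}+\Theta^h-f^*K_{\wZ}+f^*A
$$
becomes $\QQ$-effective after adding an $f$-exceptional divisor.

Cut the preimage of $\Gamma$ in $U$ down to a curve by general very ample divisors, and let $\gamma$ be a component. It is a moving curve which dominates $\Gamma$ and misses any given subset of codimension 2 in $U$. So its lift to $\wU$ meets no divisor that is exceptional over $U$. Letting $A$ tend to zero, we obtain
$$
f^*K_{\wZ}\cdot\gamma\leqslant(K_{\wU}+\Theta^h)\cdot\gamma
=-(\Theta-\Theta^h)\cdot\gamma\leqslant-(t_i-e)\,H\cdot\gamma.
$$
Since $t_i>\tau$, the proposition follows. Q.E.D.\vspace{0.3cm}

{\bf 6. Forms of small degree.} We next show that a $D$-pair is almost transversal to any complete intersection of small degree whose singular set has large codimension.

{\bf Proposition 3.} {\it Let $f_1,\dots,f_k$ be forms of degrees $d_j\geqslant d_0>D+1$, and put $d=\sum d_j$. Assume that their differentials are linearly independent outside a closed set $\Pi\subset\PP$. If $n-\dim\Pi$ is large compared with $D$ and $d$, then the pair
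$$
\Big(Y_1,\ \Lambda+\Big(1-\frac{D+1}{d_0}\Big)\sum\operatorname{div}f_j\Big)
$$
is lc.}

{\bf Proof.} Let $c\in[0,1]$ be the lc threshold of $\sum\operatorname{div}f_j$, and let $v$ compute it. Discard the forms that do not vanish on the centre $Z$ of $v$. This changes neither $c$ nor $v$, and at least one form remains. With the new values of $k$ and $d$, it suffices to prove that $(1-c)d\leqslant D+1$.

Apply Proposition 2 to $\Psi=c\sum\operatorname{div}f_j$. By (\ref{dimZ}), $Z'\not\subset\Pi$, so
$$
\kappa=n-\dim Z'-k\geqslant0.
$$
Also, $\kappa$ is bounded in terms of $D$ and $d$. Choose $\wZ$ so that the affine tangent spaces of $Z'$ form a subbundle of $\OO^{n+1}$. Let ${\cal N}$ be the quotient bundle, of rank $\kappa+k$. The differential of $\wZ\to\PP$ and the Euler sequence show that
$$
K_{\wZ}+(\dim Z'+1)H-c_1({\cal N})
$$
is effective. By Proposition 2,
\begin{equation}\label{upper}
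c_1({\cal N})\cdot\Gamma\leqslant(cd+D+1-k)\,H\cdot\Gamma.
\end{equation}

We now bound this degree from below. The part of $\Phi$ lying in $B_i\cup h^{-1}(\Pi)$ has dimension at most $\dim\Pi+D+1$. So a general complete intersection in $\Phi$ of dimension $\kappa k+1$ misses it. Let $\Phi'$ be a resolution of this complete intersection which maps to $\wZ$. We may take $\Gamma$ on $\Phi'$, where its class is a positive multiple of $H^{\kappa k}$.

On $\Phi'$ the differentials $df_j$ give a surjection
$$
\OO^{n+1}\longrightarrow{\cal E}=\bigoplus_j\OO((d_j-1)H),
$$
which factors through ${\cal N}$. Let ${\cal M}$ be its kernel, and ${\cal K}$ the kernel of ${\cal N}\to{\cal E}$. Then ${\cal K}$ is a quotient of ${\cal M}$ of rank $\kappa$.

General vectors $u_1,\dots,u_{\kappa}\in\CC^{n+1}$ give sections of ${\cal E}$. Their common zero set is a non-singular curve $\Gamma'$, whose class is again a positive multiple of $H^{\kappa k}$. Along $\Gamma'$ the $u_i$ are sections of ${\cal M}$. The incidence variety of all $(x,u_1,\dots,u_{\kappa})$ with $u_i\in{\cal M}_x$ is irreducible, and on a dense open subset of it the $u_i$ generate ${\cal K}_x$. Hence the $u_i$ generate ${\cal K}$ at the generic points of $\Gamma'$. So $c_1({\cal K})\cdot\Gamma'\geqslant0$, and therefore
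$$
c_1({\cal N})\cdot\Gamma\geqslant c_1({\cal E})\cdot\Gamma=(d-k)\,H\cdot\Gamma.
$$
Together with (\ref{upper}), this gives $(1-c)d\leqslant D+1$. Q.E.D.\vspace{0.3cm}

{\bf 7. The branch divisor.} The degree of $W$ is close to $2n$, so Proposition 3 does not apply to it. We apply it instead to the Taylor polynomials of $F$. For $p\in W$, choose coordinates with $p=(1:0:\dots:0)$ and write
$$
F=\sum_{i\geqslant1}x_0^{2m-i}q_i(x_1,\dots,x_n),\qquad
f_j=\sum_{i=1}^jx_0^{j-i}q_i,
$$
where $q_i$ is homogeneous of degree $i$.

{\bf Lemma 2.} {\it Let $p$ be a general point of a subvariety $Z\subset W$, and let $2\leqslant k\leqslant2m$. The differentials of $f_2,\dots,f_k$ are linearly independent outside a set of codimension at least $\dim Z-s-k$ in $\PP$.}

{\bf Proof.} Let $F_j(p,x)$ be the component of $F(p+x)$ of degree $j$ in $x$, where $2\leqslant j\leqslant k$. The equations $\partial F_j/\partial x_i=0$, $0\leqslant i\leqslant n$, define a subset of $\PP\times\PP$ which meets the diagonal in $\Sing W$. So this subset has dimension at most $n+s$.

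Put $b=n+s-\dim Z$. For general $p\in Z$, the critical set of $F_j(p,\cdot)$ in $\CC^{n+1}$ has dimension at most $b+1$. The form $q_j$ is the restriction of $F_j(p,\cdot)$ to $x_0=0$, so its critical set in $\CC^n$ has dimension at most $b+2$. The same bound holds for every non-zero combination $\sum\lambda_jq_j$, as one sees by passing to its leading form.

Hence $dq_2,\dots,dq_k$ are dependent on a cone of dimension at most $b+k$. The degeneracy set of the $df_j$ meets the hyperplane $x_0=0$ inside the projectivization of this cone. So it has dimension at most $b+k$. Q.E.D.

{\bf Proposition 4.} {\it Fix $D$ and $0<\eta<\frac12$, and let $n$ be large. For every $D$-pair and every divisorial valuation $v$ the following holds.

{\rm (i)} If the centre of $v$ on $\PP$ has dimension $\geqslant\eta n$, then $\varphi(v)\geqslant(1-\eta)v(W)$.

{\rm (ii)} In all cases, $\varphi(v)\geqslant(\frac12-\eta)v(W)$.

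{\rm (iii)} An exceptional divisor $E$ with $\varphi(E)=0$ is not special.}

{\bf Proof.} (i) We may assume that the centre lies in $W$. Let $p$ be a general point of it. We show that $(Y_1,\Lambda+(1-\eta)W)$ is lc at every point $y$ over $p$.

Choose $d_0$ with $c=1-(D+1)/d_0>1-\eta$, and then $k$ with
$$
c(k-d_0)-D-2\geqslant(1-\eta)(k+1).
$$
These numbers depend only on $D$ and $\eta$. By Lemma 2 and Proposition 3, the pair $(Y_1,\Lambda+\Psi)$ is lc for $\Psi=c\sum_{j=d_0}^{k-1}\operatorname{div}f_j$.

Consider the ideal ${\mathfrak a}=(F)+{\mathfrak m}_p^{k+1}$. Let $w$ be a divisorial valuation centred at $p$, and put $\nu=w({\mathfrak m}_p)$. If $w(F)\geqslant k\nu$, then $w(f_j)\geqslant(j+1)\nu$ for $j<k$. In this case Proposition 1, (iii) gives
$$
\varphi(w)\geqslant\big(\tau-2+c(k-d_0)\big)\nu\geqslant\big(n+(1-\eta)(k+1)\big)\nu,
$$
while $w({\mathfrak a})\leqslant(k+1)\nu$. If $w(F)<k\nu$, the same proposition with $\Psi=0$ gives $\varphi(w)\geqslant(\tau-2)\nu$, while $w({\mathfrak a})<k\nu$. Since $n$ is large, in both cases
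\begin{equation}\label{lcta}
\frac{\varphi(w)}{w({\mathfrak a})}\geqslant\frac{n}{k+1}+1-\eta.
\end{equation}

At a point of a klt pair, the lc threshold of a sum of ideals is at most the sum of their thresholds. This follows from the summation formula for multiplier ideals \cite{Takagi,JM}. Apply it to $(Y_1,(1-\varepsilon)\Lambda)$ at $y$. As ${\mathfrak m}_p$ has $n$ generators, $\lct_y({\mathfrak m}_p)\leqslant n$. Hence
$$
\lct_y({\mathfrak a})\leqslant\lct_y(W)+\frac{n}{k+1}.
$$
By (\ref{lcta}), $\lct_y(W)\geqslant1-\eta$. Now let $\varepsilon\to0$.

(ii) Let $c$ be the lc threshold of $W$ with respect to $(Y_1,\Lambda)$, and assume that $c<1-\eta$. By (i), a valuation computing it has centre of dimension less than $\eta n$. Proposition 1, (ii) gives $\tau-2cm-2<\eta n$. Since $m\leqslant n$ and $n$ is large, $c\geqslant\frac12-\eta$.

(iii) By (ii), $\omega_E=0$. The centre $C$ of $E$ on $Y_1$ is a stratum of a dlt pair. So $C$ is normal, and $\CC(E)$ is purely transcendental over $\CC(C)$. By Proposition 1, (ii), the image of $C$ in $\PP$ has dimension at least $\tau-2$. Hence $W|_C$ has a component whose image has dimension at least $\tau-3$.

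By (i), the pair $(Y_1,\Lambda+(1-\eta)W)$ is lc at the generic point of this component. By adjunction to $C$, the multiplicity of the component in $W|_C$ is at most $1/(1-\eta)<2$. So $F/x^{2m}$ is not a square in $\CC(C)$, nor in $\CC(E)$. Q.E.D.

We shall use (iii) in the following form.

{\bf Corollary 2.} {\it Fix $D$ and let $n$ be large. Let $Y$ be a model, $\Delta$ a reduced exceptional divisor, $E$ a component of $\Delta$, and $N$ a semiample class. Assume that $K_Y+\Delta+N+(n-D)H$ is not pseudoeffective. Assume also that $K_Y+\Delta+N$ is $\QQ$-linearly equivalent over $\PP$ to an effective divisor $G$ not containing $E$. Then $E$ is not special.}

{\bf Proof.} Add a small general ample divisor to $N$ and to $G$, and represent $N$ by a general member with small coefficients. Then $(Y,\Delta+N)$ is a $D$-pair, and $\varphi(E)=0$ by (\ref{phi}). Q.E.D.\vspace{0.3cm}

{\bf 8. Moving curves of bounded degree.} This is the only section where the boundedness of Fano varieties is used. It is applied in dimension at most $D+2$.

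{\bf Proposition 5.} {\it For every $D$ there is an integer $a_0\geqslant1$ with the following property. Let $n$ be large, and let $(Y,\Lambda)$ be a $D$-pair with coefficients at most $\frac12$. Then there are a number $t\in\QQ$, an effective divisor $G\sim_{\QQ}K_Y+\Lambda+tH$ and a moving curve $\ell\subset Y$ with $G\cdot\ell=0$. Every exceptional divisor $E$ which meets $\ell$ is non-special and has $a_E\leqslant a_0$.}

{\bf Proof.} Take $t=t_l$. The nef class $K_{Y_l}+\Lambda+t\HH$ is semiample by the base point free theorem, and $Y\dashrightarrow Y_l$ is non-positive for it. This gives $G$.

Let $Q$ be a general fibre of $g_l$. By Proposition 1, $\dim Q\geqslant\tau$, and $B_l\cap Q$ has codimension at least $\tau$ in $Q$. For $i\leqslant\tau-2$ put $Q_i=Q\cap H_1\cap\dots\cap H_i$. These varieties are connected because $\HH$ is ample. They are normal, being strata of a dlt pair. Adjunction gives boundaries $\Lambda_i$ with
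$$
-(K_{Q_i}+\Lambda_i)\equiv(t-i)\HH.
$$
The pairs $(Q_i,\Lambda_i)$ are $\frac12$-lc. To see this, write the pull back of $K_{Y_l}+\Lambda+i\HH$ to a common log resolution of $Y$ and $Y_l$ as $K+\Omega+iH$. Discrepancies do not decrease in the minimal model program, so the coefficients of $\Omega$ are at most $\frac12$. This property survives restriction to a general fibre and to general members of the free system $|H|$.

Put $Q'=Q_{\tau-2}$, so that $2\leqslant\dim Q'\leqslant D+2$. Varieties of bounded dimension carrying a $\frac12$-lc log Fano pair form a bounded family \cite[Theorem 1.1]{Bir21}. So $Q'$ has a very ample divisor of bounded degree, and a general curve section $\ell$ satisfies
$$
\HH\cdot\ell\leqslant-K_{Q'}\cdot\ell\leqslant c_0,
$$
where $c_0$ depends only on $D$.

The set $B_l\cap Q$ has codimension at least 2 in $Q'$. Hence, for general choices, $\ell$ misses any given subset of codimension 2 in $Y_l$. It is therefore a moving curve on $Y$, and $G\cdot\ell=0$. Moreover,
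\begin{equation}\label{ell}
K_Y\cdot\ell\leqslant-\tau H\cdot\ell,\qquad\sum a_EE\cdot\ell\leqslant(D+1)H\cdot\ell.
\end{equation}
So we may take any integer $a_0\geqslant(D+1)c_0$.

It remains to show that an exceptional divisor $E$ meeting $\ell$ is not special. Such an $E$ is a horizontal divisor on $Y_l$. A nef integral divisor of bounded degree on a klt variety in a bounded family has bounded Cartier index \cite[Lemma 2.25]{Bir19}. By effective base point freeness \cite{Kol93}, the class $j\HH|_{Q'}$ is then free for some $j$ depending only on $D$. By Lemma 1, $j\HH|_Q$ is free as well.

Pass to a higher model $Y$ on which the mobile part $N$ of $|j\HH+g_l^*A|$ is free, where $A$ is sufficiently ample on $T_l$. Then $N$ is integral, $N|_E$ is big and $N\cdot\ell=jH\cdot\ell$.

A general fibre $E_z$ of $E\to\mu(E)$ has dimension at most $a_E\leqslant a_0$. Since $N$ is free and big on it, $K_{E_z}+(a_0+1)N$ has a non-zero section. By relative Kawamata--Viehweg vanishing, the map
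$$
\mu_*\OO_Y(K_Y+E+(a_0+1)N)\longrightarrow\mu_*\OO_E(K_E+(a_0+1)N)
$$
is surjective, and its target is non-zero. So $K_Y+E+(a_0+1)N$ is linearly equivalent over $\PP$ to an effective divisor not containing $E$. By (\ref{ell}), the class
$$
K_Y+E+(a_0+1)N+(n-D')H
$$
is negative on $\ell$ for $D'=2D+2+(a_0+1)j$. Corollary 2, applied with $D'$, completes the proof. Q.E.D.\vspace{0.3cm}

{\bf 9. Proof of Theorem 3.} Let $a_0$ be the constant of Proposition 5 for $D=4r$, and put
$$
\varepsilon=\frac1{2a_0+1},\qquad\eta=\frac{\varepsilon}8.
$$
These numbers depend only on $r$.

Write $M=dH-E_M$. Let ${\mathfrak b}\subset\OO_V$ be the base ideal of the linear system defined by a free multiple of $M$. Take any double model on which ${\mathfrak b}$, $\iota^*{\mathfrak b}$ and ${\mathfrak b}+\iota^*{\mathfrak b}$ become invertible. The class $dH-\min(E_M,\iota^*E_M)$ is semiample and invariant. So it equals $\sigma^*L_0$ for a semiample class $L_0$ on $Y$. We have $L_0=L+\Xi$, where
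$$
\Xi=\sum\xi_EE,\qquad\sigma^*\Xi=\tfrac12|E_M-\iota^*E_M|,
$$
the absolute value being taken coefficientwise. If $\xi_E>0$, then $\sigma^{-1}(E)$ is reducible, so $E$ is special. Also,
\begin{equation}\label{ML}
M-\sigma^*L=\tfrac12(\iota^*E_M-E_M)\geqslant-\sigma^*\Xi.
\end{equation}

{\bf Lemma 3.} {\it For every exceptional divisor $E$ we have $\xi_E\leqslant\eta a_E$.}

{\bf Proof.} Assume the contrary. Then $\lambda=\min_E(a_E+1)/\xi_E$ is at most $2/\eta$, and the minimum is attained at a special divisor $E_0$. Let $\Delta$ be the sum of all exceptional divisors. Over $\PP$ we have
$$
K_Y+\Delta+\lambda L\sim_{\QQ}\sum(a_E+1-\lambda\xi_E)E+\lambda L_0.
$$
For a general member of $L_0$, the right hand side is effective and does not contain $E_0$.

On the other hand, $\Delta\leqslant K_{Y/\PP}$. If $K_Y+\Delta+\lambda L+(n-D)H$ is pseudoeffective, then so is
$$
\tfrac2{\eta}(K_{Y/\PP}+L)-(D+1)H.
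$$
For $D\geqslant4r/\eta$ this is impossible, because $\delta(L)\leqslant2r$. So $E_0$ is not special by Corollary 2, a contradiction. Q.E.D.

Call an exceptional divisor $E$ {\it good} if it is not special and $a_E\leqslant a_0$, and {\it bad} otherwise. Put
$$
\Theta=\sum_{\rm bad}a_EE,\qquad
\Lambda=\frac1{1-\varepsilon}\Big(L+\varepsilon\sum_{\rm good}a_EE\Big),
$$
where $L$ is represented by a general member with small coefficients. By the choice of $\varepsilon$, the coefficients of $\Lambda$ are at most $\frac12$. For every $t$ we have
\begin{equation}\label{key}
K_{Y/\PP}+L-(1-\varepsilon)(n+1-t)H\sim_{\QQ}(1-\varepsilon)(K_Y+\Lambda+tH)+\varepsilon\Theta.
\end{equation}
For $t=n-4r$ the left hand side is not pseudoeffective. Hence $(Y,\Lambda)$ is a $4r$-pair.

Take $t$, $G$ and $\ell$ from Proposition 5. The curve $\ell$ meets no bad divisor. So the class (\ref{key}) is effective and has degree zero on $\ell$. It follows that $\delta=(1-\varepsilon)(n+1-t)$, and claim (i) holds. By (\ref{can}), the class $K_{\wV/V}+M-\delta H$ has degree zero on $\sigma^*\ell$. Therefore $\delta(M)\leqslant\delta$.

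It remains to prove (ii), which gives the opposite inequality. By (\ref{can}), (\ref{ML}) and (\ref{key}), the class $K_{\wV/V}+M-\delta H$ is the sum of an effective divisor and the pull back of
\begin{equation}\label{final}
(1-\varepsilon)G+\varepsilon\Theta-\sum\big(\lfloor\omega_E/2\rfloor+\xi_E\big)E.
\end{equation}
Only bad divisors contribute to the last sum. So it suffices to show that every bad divisor $E$ has positive coefficient in (\ref{final}).

Put $g=\mult_EG$. We claim that
\begin{equation}\label{g}
g\geqslant\lfloor\omega_E/2\rfloor-2\eta a_E.
\end{equation}
This is clear if $\omega_E\leqslant1$, so let $\omega_E\geqslant2$. By (\ref{phi}), $g\geqslant\varphi(E)-1$. If $\dim\mu(E)\geqslant\eta n$, then Proposition 4, (i) and (\ref{omega}) give
$$
g\geqslant\omega_E-1-\eta a_E\geqslant\omega_E/2-\eta a_E.
$$
Otherwise $a_E\geqslant(1-\eta)n-1\geqslant1/\eta$, and Proposition 4, (ii) gives
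$$
g\geqslant\omega_E/2-\eta a_E-1\geqslant\omega_E/2-2\eta a_E.
$$
This proves (\ref{g}). By (\ref{g}), (\ref{omega}) and Lemma 3, the coefficient of $E$ in (\ref{final}) is at least
$$
\varepsilon a_E-\varepsilon\lfloor\omega_E/2\rfloor-3\eta a_E\geqslant\Big(\frac{\varepsilon}2-3\eta\Big)a_E=\eta a_E>0.
$$
This completes the proof of Theorem 3, and hence of Theorems 1 and 2. Q.E.D.\vspace{0.3cm}

{\bf 10. Historical remarks.} Birational superrigidity of non-singular double spaces of index one is due to Iskovskikh \cite{Isk} in dimension three and to Pukhlikov \cite{P89} in higher dimensions. The Mori structures on a Fano variety of index two were first described by Grinenko \cite{Grin}, for the double Veronese cone. Pukhlikov then treated general double spaces \cite{P10} and general hypersurfaces \cite{P16} of index two.

The starting point of this paper is \cite{P19}, which covers double spaces of index two with quadratic singularities, under conditions of general position. Its results hold from dimension 8 on and also describe the total spaces of the Mori fibrations. In these two respects they are not contained in Theorem 1. We know of no earlier description of all Mori structures on a family of complex Fano manifolds of Picard number one and index three or more, apart from the classical case of the plane.

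For hypersurfaces of index $r$ and large degree, \cite[Conjecture 1]{P16} predicts that the base of a rationally connected fibration has dimension at most $r-1$, with equality only for linear projections. Corollary 1, (i) is the counterpart for double spaces of large dimension. In the case of equality the subspaces need not come from one projection: for $r=3$, the map $(x_0/x_1,\,x_2/x_3)$ is an example. Non-rationality of very general double spaces in our range is known from Koll\'ar's method \cite[V.5]{Kol96}, which does not identify the Mori structures.

Several of the ideas used above come from earlier work. Structures of weight $m$ are a variant of the $\#$-minimal models of Reid and Mella \cite{Mella}. Andreatta \cite{And} developed the minimal model program with scaling as a form of adjunction theory. The Riemann--Roch estimate in Section 4 is of the kind used in classifying threefolds with an ample del Pezzo divisor \cite{CF}. The forms $f_j$ in Section 7 define Pukhlikov's hypertangent divisors, and the curve $\Gamma'$ in Section 6 is related to his method of cones \cite{P13}. The intersection with the diagonal in Lemma 2 is Birch's argument \cite{Birch}. Zhuang \cite{Zhuang} used vanishing theorems to exclude centres of small dimension on high-dimensional Fano varieties of index one; Proposition 1 plays a similar role here.

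\begin{thebibliography}{99}\small
\bibitem{Ambro} F. Ambro, Quasi-log varieties. Proc. Steklov Inst. Math. {\bf 240} (2003).
\bibitem{And} M. Andreatta, Minimal Model Program with scaling and adjunction theory. arXiv:1107.4878.
\bibitem{Birch} B. J. Birch, Forms in many variables. Proc. Roy. Soc. London A {\bf 265} (1962).
\bibitem{Bir19} C. Birkar, Anti-pluricanonical systems on Fano varieties. Ann. of Math. {\bf 190} (2019).
\bibitem{Bir21} C. Birkar, Singularities of linear systems and boundedness of Fano varieties. Ann. of Math. {\bf 193} (2021).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. {\bf 23} (2010).
\bibitem{CF} F. Campana and H. Flenner, Projective threefolds containing a smooth rational surface with ample normal bundle. J. Reine Angew. Math. {\bf 440} (1993).
\bibitem{Fujino} O. Fujino, Notes on the weak positivity theorems. arXiv:1406.1834.
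\bibitem{Fujita} T. Fujita, Classification theories of polarized varieties. Cambridge Univ. Press, 1990.
\bibitem{Grin} M. M. Grinenko, Mori structures on a Fano threefold of index 2 and degree 1. Proc. Steklov Inst. Math. {\bf 246} (2004).
\bibitem{Isk} V. A. Iskovskikh, Birational automorphisms of three-dimensional algebraic varieties. J. Soviet Math. {\bf 13} (1980).
\bibitem{JM} S.-Y. Jow and E. Miller, Multiplier ideals of sums via cellular resolutions. Math. Res. Lett. {\bf 15} (2008).
\bibitem{Kol93} J. Koll\'ar, Effective base point freeness. Math. Ann. {\bf 296} (1993).
\bibitem{Kol96} J. Koll\'ar, Rational curves on algebraic varieties. Springer, 1996.
\bibitem{Kol13} J. Koll\'ar, Singularities of the minimal model program. Cambridge Univ. Press, 2013.
\bibitem{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties. Cambridge Univ. Press, 1998.
\bibitem{KP} A. Kuznetsov and Yu. Prokhorov, On higher-dimensional del Pezzo varieties. arXiv:2206.01549.
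\bibitem{Mella} M. Mella, $\#$-minimal models of uniruled 3-folds. Math. Z. {\bf 242} (2002).
\bibitem{P89} A. V. Pukhlikov, Birational automorphisms of a double space and a double quadric. Math. USSR Izv. {\bf 32} (1989).
\bibitem{P10} A. V. Pukhlikov, Birational geometry of Fano double spaces of index two. arXiv:0812.3863.
\bibitem{P13} A. V. Pukhlikov, Birationally rigid varieties. Amer. Math. Soc., 2013.
\bibitem{P16} A. V. Pukhlikov, Birational geometry of Fano hypersurfaces of index two. arXiv:1310.2572.
\bibitem{P19} A. V. Pukhlikov, Birational geometry of singular Fano double spaces of index two. arXiv preprint, December 2019.
\bibitem{Reid} M. Reid, Young person's guide to canonical singularities. Proc. Sympos. Pure Math. {\bf 46} (1987).
\bibitem{Takagi} S. Takagi, Formulas for multiplier ideals on singular varieties. Amer. J. Math. {\bf 128} (2006).
\bibitem{Viehweg} E. Viehweg, Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces. Adv. Stud. Pure Math. {\bf 1} (1983).
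\bibitem{Zhuang} Z. Zhuang, Birational superrigidity and K-stability of Fano complete intersections of index one. arXiv:1802.08389.
\end{thebibliography}

\end{document}
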